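\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}
\newcommand{\N}{\mathcal{N}}
\newcommand{\opt}{\mathrm{OPT}}
\allowdisplaybreaks

\begin{document}

\title{Computing approximate pure Nash equilibria\\ in undirected network design games}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a network design game, each of $n$ players connects a pair of terminals, and the users of an edge share its cost. Computing a pure Nash equilibrium is PLS-complete even in undirected networks. To our knowledge, the best approximation of the equilibrium condition achieved in polynomial time for general terminal pairs is the factor $n^{\epsilon}$ of Bil\`o et al.~\cite{BFMM}. We give a deterministic polynomial-time algorithm that computes an $O(\log^3 n)$-approximate pure Nash equilibrium in every undirected network. Its social cost is at most $2H_n$ times the optimum. The equilibrium guarantee extends to all cost functions with economies of scale, and it remains polylogarithmic for weighted players. We build on an idea of Skopalik and Ravindran Vijayalakshmi~\cite{SV}: part of the dynamics is driven by modified cost functions, chosen so that a smoothness inequality holds for every subset of players. The linear program that enforces our inequality also gives an $O(\log^2 n)$-approximation for non-uniform multicommodity buy-at-bulk network design. This improves the factor $O(\log^4 n)$ of Chekuri et al.~\cite{CHKS}, and the factor $O(\log^3 n)$ known for polynomially bounded demands~\cite{KN}.
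\end{abstract}

\section{Introduction}

Network design games, introduced by Anshelevich et al.~\cite{ADKTWR}, are the standard model of selfish users who build a network together. Each player selects a path between her two terminals. In the \emph{Shapley} game, every edge has a fixed cost that is split equally among its users. This is a congestion game, so the potential function of Rosenthal~\cite{R} shows that a pure Nash equilibrium exists. The same function shows that some equilibrium costs at most $H_n=\sum_{i\le n}1/i$ times the optimum~\cite{ADKTWR}. Neither argument is efficient. We ask how close to an equilibrium one can get in polynomial time. Here a state is an \emph{$\alpha$-approximate} equilibrium if no player can reduce her cost by a factor of more than $\alpha$.

\subsubsection*{Equilibria in network design}
Anshelevich et al.~\cite{ADKTWR} show that best response dynamics can take exponentially many steps. Stopping the dynamics early gives only an additive guarantee in terms of the total cost, which says nothing about players who pay little. Syrgkanis~\cite{Sy} proves that computing an exact equilibrium is PLS-complete in directed networks, and Bil\`o et al.~\cite{BFMM} prove it for undirected ones. The latter paper also gives an algorithm for monotone games with polynomially decreasing costs. It achieves a factor of about $\gamma$, in time that is polynomial for $\gamma=n^{\Omega(1)}$ and quasi-polynomial for constant $\gamma$. Albers and Lenzner~\cite{AL} show that an optimal undirected network is an $H_n$-approximate equilibrium if all players have a common terminal, and that this fails for general pairs.

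With weighted players, exact equilibria need not exist. Chen and Roughgarden~\cite{CR} prove the existence of $O(\log w_{\max})$-approximate equilibria that cost $O(\log W)$ times the optimum, where $w_{\max}$ is the largest weight and $W$ is the total weight.

Much more is known when costs \emph{increase} with the load. Caragiannis et al.~\cite{CFGS11,CFGS15} compute constant-factor approximate equilibria for polynomial costs of constant degree, by letting the players move in phases according to their costs; see also~\cite{GNS}. Their factor is governed by the worst ratio between the potential of an equilibrium and the minimum potential. Skopalik and Ravindran Vijayalakshmi~\cite{SV} improve the factor by letting the cheaper players of each phase respond to modified cost functions. These functions are designed to satisfy a smoothness condition for every subset of players. For cut games, Caragiannis and Jiang~\cite{CJ} add to such phases coordinated moves found by semidefinite programming.

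\subsubsection*{Buy-at-bulk network design}
The underlying optimization problem asks to route $n$ demands at minimum total cost, where each edge has its own monotone subadditive cost function. An $O(\log n)$-approximation is known for a single sink~\cite{MMP}. For general pairs, Charikar and Karagiozova~\cite{CK} give the first nontrivial guarantee. Chekuri et al.~\cite{CHKS} achieve $O(\log^4n)$, and Kortsarz and Nutov~\cite{KN} achieve $O(\log^3 n)$ for polynomially bounded demands. Andrews~\cite{A} rules out a constant factor under a standard complexity assumption.

\subsubsection*{Our Contribution}
We show that a polylogarithmic factor can be achieved in polynomial time in every undirected network. The result covers all games with \emph{economies of scale}, in which the total cost of an edge is non-decreasing in its load and the cost per unit is non-increasing. Logarithms are to base two.

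\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given an undirected weighted network design game with economies of scale and a state $s^0$, computes an $\alpha$-approximate pure Nash equilibrium with
\[\alpha=O\big(\log^2(2n)\cdot\log(2W)\cdot\log(2w_{\max})\big).\]
Its social cost is at most $H_W$ times that of $s^0$. For $n\ge2$ unweighted players, $\alpha=O(\log^3n)$.
\end{theorem}

The weights may be encoded in binary. Table~\ref{tab} lists the resulting bounds for a suitable choice of $s^0$. We do not obtain a constant factor, and we have not optimized the constants in our bounds.

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Game & Previous $\alpha$ & \textbf{Our $\alpha$} & Cost$/\opt$\\
\hline
Shapley, unweighted & $n^{\epsilon}$ \cite{BFMM} & $O(\log^3n)$ & $2H_n$\\
General, unweighted & $n$ (trivial) & $O(\log^3n)$ & $O(\log^3 n)$\\
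Shapley, weighted & $W$ (trivial) & $O(\log^2n\log^2W)$ & $2H_W$\\
\hline
\end{tabular}
\caption{Approximate equilibria computable in polynomial time in undirected networks. The previous bounds are the best that we know of.}
\label{tab}
\end{table}

We take from~\cite{SV} the use of modified costs to obtain smoothness for all subsets of players. Two further steps are needed when costs decrease. First, no modification of the costs makes unilateral stability sufficient (Observation~\ref{obs}). We therefore apply the modified costs to moves of groups, which we find with a linear program. Second, earlier analyses bound the final potential by what the players paid at their last moves. This bound is false here, because the players who made a path cheap may leave it later. Our modified costs ignore all departures, which removes this difficulty.

The method that finds the group moves has a second consequence.

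\begin{theorem}\label{thm:bab}
Non-uniform multicommodity buy-at-bulk network design in undirected graphs, with $n\ge2$ pairs and arbitrary demands, has a deterministic polynomial-time $O(\log^2n)$-approximation algorithm.
\end{theorem}

\section{Definitions and Preliminaries}\label{sec:prelim}

A game consists of an undirected graph $(V,E)$ with $m$ edges and a set $\N$ of $n$ players. Player $u$ has terminals $a_u,\bar a_u\in V$ and a positive integer weight $w_u$. Her strategies are the paths between her terminals, and we assume that one exists. In a state $s=(s_u)_{u\in\N}$, the load $x_e(s)$ is the total weight of the players who use $e$. The cost of player $u$ is
\[c_u(s)=w_u\sum_{e\in s_u}f_e(x_e(s)).\]
We write $c_F(s)=\sum_{u\in F}c_u(s)$ for $F\subseteq\N$. The social cost is $c(s)=c_\N(s)$.

We assume that $f_e\ge0$ is non-increasing and that $xf_e(x)$ is non-decreasing. Equivalently,
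\begin{equation}\label{eq:scale}
f_e(x)\le f_e(i)\le\frac xi\,f_e(x)\qquad\text{for }1\le i\le x.
\end{equation}
In the Shapley game, $f_e(x)=f_e(1)/x$. The values $f_e(x)$ for $x\le W$ are rationals that can be computed in polynomial time. We set $f_e(x)=f_e(W)$ for $x>W$, which preserves~\eqref{eq:scale}.

A path $Q$ is a \emph{$p$-move} for $u$ if $c_u(Q,s_{-u})<c_u(s)/p$. A state without $p$-moves is a $p$-approximate pure Nash equilibrium. A best response is found by a shortest path computation.

Let $\phi_e(x)=\sum_{i=1}^xf_e(i)$ and $\phi(s)=\sum_e\phi_e(x_e(s))$. For unit weights this is Rosenthal's potential. The two lemmas of this section are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:harmonic}
For integers $1\le r\le x$,
\[rf_e(x)\le\phi_e(x)-\phi_e(x-r)\le H_r\cdot rf_e(x).\]
In particular, $c(s)\le\phi(s)\le H_W\,c(s)$ for every state $s$.
\end{lemma}

\subsection{Smoothness with Modified Costs}

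The modified cost functions of~\cite{SV} lie between $f_e$ and $\lambda f_e$. In every equilibrium of the modified game, the potential of every subset of players is within a factor $\lambda$ of its minimum. The approximation factor obtained is essentially $\lambda$. In network design, these requirements force $\lambda\ge\sqrt n$.

\begin{observation}\label{obs}
Let $n$ unweighted players choose between two parallel Shapley edges, of cost $n/\lambda$ and $1$. Under any modified cost functions between $f_e$ and $\lambda f_e$, it is an equilibrium for everybody to use the first edge. The potential of this state is $n/\lambda$ times that of the state in which everybody uses the second edge.
\end{observation}

Indeed, each player sees a cost of at most $1$ on the first edge and at least $1$ on the second. We therefore define modified costs for groups of players.

Let $f'_e(i)=f_e(2^{\lfloor\log i\rfloor})$. This function is non-increasing, and $f_e\le f'_e\le2f_e$ by~\eqref{eq:scale}. For a state $s$ and an integer $y\ge0$, define
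\[g^s_e(y)=\sum_{i=1}^{y}f'_e(x_e(s)+i),\]
and interpolate linearly between integers. The function $g^s_e$ is non-decreasing and concave with $g^s_e(0)=0$, so it is subadditive. The rounding in $f'_e$ allows us to evaluate it in polynomial time.

A \emph{routing} $P=(P_u)_{u\in F}$ of a set $F\subseteq\N$ gives a strategy to each player of $F$. Let $y_e(P)$ be the total weight of the players $u\in F$ with $e\in P_u$. The \emph{modified cost} of $P$ is
\[g^s(P)=\sum_{e\in E}g^s_e(y_e(P)).\]
Thus $P$ is charged as if it were added on top of $s$, with nobody leaving her old path.

\subsubsection*{Strongly smooth states}

\begin{definition}\label{def:smooth}
A state $s$ is \emph{strongly $\lambda$-smooth on} $A\subseteq\N$ if $c_F(s)\le\lambda\, g^s(P)$ for every $F\subseteq A$ and every routing $P$ of $F$. A routing $P$ of a nonempty set $F$ is a \emph{group move} if $g^s(P)\le c_F(s)/4$.
\end{definition}

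A group move may hurt some members of the group. The next lemma shows that it lowers the potential, and it bounds the effect on all other players.

\begin{lemma}\label{lem:move}
Let $P$ be a routing of $F$, and let $s'=(P,s_{-F})$.
\begin{enumerate}
\item[(a)] $\phi(s)-\phi(s')\ge c_F(s)-2g^s(P)$.
\item[(b)] For every $v\notin F$ and every strategy $Q$ of $v$,
\[|c_v(Q,s'_{-v})-c_v(Q,s_{-v})|\le c_F(s)+g^s(P).\]
\item[(c)] If $F=\{u\}$, then $g^s(P)\le2H_{w_u}c_u(s')$.
\end{enumerate}
\end{lemma}

\begin{definition}
A \emph{$\lambda$-test} receives a state $s$ and a set $A$ of players with positive costs. It either returns a group move of a subset of $A$, or correctly reports that $s$ is strongly $\lambda$-smooth on $A$.
\end{definition}

\section{Approximate Equilibria in Network Design Games}

We first show that a $\lambda$-test suffices to compute an approximate equilibrium. In Section~\ref{sec:test} we construct a test with $\lambda=O(\log^2(2n))$.

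Algorithm~\ref{alg} runs in phases with decreasing cost thresholds $b_1>b_2>\cdots$, as in~\cite{CFGS15}. In phase $i$, players who pay more than $b_i$ make $p$-moves with respect to their true costs. Players who pay between $b_{i+1}$ and $b_i$ make group moves with respect to the modified costs. At the end of the phase, the former are frozen. The latter are left in a strongly smooth state, which limits the potential that they can release in the next phase.

\begin{algorithm}[ht]
\caption{Computing a $2p$-approximate pure Nash equilibrium.}\label{alg}
\begin{algorithmic}[1]
\renewcommand{\algorithmicrequire}{\textbf{Input:}}
\REQUIRE A game, a state $s^0$, and a $\lambda$-test with $\lambda\ge4$.
\STATE Set $p=8\lambda\lceil1+\log W\rceil\lceil1+\log w_{\max}\rceil$ and $\Delta=24p^2n^2m$.
\STATE Set $s=s^0$, $i=1$ and $b_1=\max_uc_u(s)$. All players are \emph{free}.
\WHILE{some free player has positive cost}
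\STATE Set $b_{i+1}=b_i/\Delta$.
\REPEAT
\IF{a free player $u$ with $c_u(s)>b_i$ has a $p$-move}
\STATE Move $u$ to a best response.
\ELSE
\STATE Run the test on $\{u\text{ free}:b_{i+1}<c_u(s)\le b_i\}$.
\STATE If it returns a group move, perform that move.
\ENDIF
\UNTIL{the test reports strong smoothness}
\STATE Freeze every free player $u$ with $c_u(s)>b_i$, and increase $i$ by one.
\ENDWHILE
\RETURN $s$
\end{algorithmic}
\end{algorithm}

\subsection{Analysis of the Algorithm}

\begin{theorem}\label{thm:reduction}
Algorithm~\ref{alg} returns a $2p$-approximate pure Nash equilibrium $s$ with $c(s)\le H_W\,c(s^0)$. The number of moves and tests is polynomial in $\lambda$ and the input size.
\end{theorem}

We prove the theorem in four lemmas. Note that $p\ge8\lambda H_WH_{w_{\max}}$.

\begin{lemma}\label{lem:step}
Suppose that the algorithm moves a set $F$ from a state $t$ to a routing $P$, and let $\delta$ be the decrease of $\phi$. Then $\delta\ge c_F(t)/2$. The cost of any strategy of a player outside $F$ changes by at most $3\delta$. If the move is a $p$-move, then $g^t(P)\le\delta/(2\lambda H_W)$.
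\end{lemma}

\begin{proof}
For a $p$-move of player $u$, Lemma~\ref{lem:move}(c) gives
\begin{equation}\label{eq:pmove}
g^t(P)\le\frac{2H_{w_{\max}}}{p}\,c_u(t)\le\frac{c_u(t)}{4\lambda H_W}.
\end{equation}
Hence every move of the algorithm has $g^t(P)\le c_F(t)/4$. Lemma~\ref{lem:move}(a) gives $\delta\ge c_F(t)/2$. The bound in Lemma~\ref{lem:move}(b) is then at most $\frac54c_F(t)\le3\delta$. The last statement follows from~\eqref{eq:pmove} and $c_u(t)\le2\delta$.
\end{proof}

The next lemma is the main step. A free player may pay as much as $\Delta b_i$ when phase $i$ begins. Nevertheless, the phase lowers the potential by far less than that.

\begin{lemma}\label{lem:key}
During phase $i$, the potential decreases by at most $pn^2m\,b_i$.
\end{lemma}

\begin{proof}
Let $s$ be the state at the start of the phase. Consider any finite initial part of the phase. Let $D$ be the decrease of $\phi$ during this part, $F$ the set of players who moved, and $P$ the routing of $F$ at its end.

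Let $r_e$ be the weight of the players of $F$ who use $e$ in $s$. The load of $e$ never falls below $x_e(s)-r_e$. By Lemma~\ref{lem:harmonic},
\[D\le\sum_e\big(\phi_e(x_e(s))-\phi_e(x_e(s)-r_e)\big)\le H_W\,c_F(s).\]
Let $F'=\{u\in F:c_u(s)>b_i\}$. For $i=1$ this set is empty. For $i\ge2$ its members were not frozen after phase $i-1$, so they pay at most $b_{i-1}$ in $s$. They thus belong to the set on which the last test of phase $i-1$ reported strong smoothness. Restricting $P$ to $F'$ does not increase its modified cost, so $c_{F'}(s)\le\lambda g^s(P)$. We obtain
\begin{equation}\label{eq:D}
D\le H_W\big(\lambda g^s(P)+nb_i\big).
\end{equation}

It remains to bound $g^s(P)$. Say that a player has \emph{visited} $e$ if one of her moves in this phase took her to a path that contains $e$. At any moment, let $Y_e$ be the total weight of the players who have visited $e$ so far, each counted once. Put $\Gamma=\sum_eg^s_e(Y_e)$. Initially $\Gamma=0$. At the end, $Y_e\ge y_e(P)$ and hence $\Gamma\ge g^s(P)$.

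Consider a move from a state $t$ to a routing $P'$. Every user of $e$ in $t$ either used $e$ in $s$ or has visited it. Thus $x_e(t)\le x_e(s)+Y_e$ before the move. The move raises $Y_e$ by at most $y_e(P')$. Since $f'_e$ is non-increasing, it raises $\Gamma$ by at most
\[\sum_e\sum_{j=1}^{y_e(P')}f'_e(x_e(s)+Y_e+j)\le g^t(P').\]
By Lemma~\ref{lem:step}, all $p$-moves together raise $\Gamma$ by at most $D/(2\lambda H_W)$. A move returned by the test raises it by at most $nb_i/4$. It raises $\Gamma$ only if some player visits some edge for the first time, which happens in at most $nm$ moves. Therefore
\[g^s(P)\le\frac{D}{2\lambda H_W}+\frac{n^2m\,b_i}{4}.\]
Substituting this into~\eqref{eq:D} gives $D\le2H_W(\lambda n^2m/4+n)b_i\le pn^2m\,b_i$.
\end{proof}

\begin{lemma}\label{lem:time}
Each phase has at most $2pn^2m\Delta$ moves, and the number of phases is polynomial in the input size.
\end{lemma}

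\begin{proof}
By Lemma~\ref{lem:step}, every move in phase $i$ lowers $\phi$ by at least $b_{i+1}/2$. The first statement follows from Lemma~\ref{lem:key}.

Let $f_{\min}$ be the smallest positive value among the $f_e(W)$. By~\eqref{eq:scale}, every positive cost is at least $f_{\min}$. A phase with $b_i<f_{\min}$ therefore freezes all players with positive cost. If the algorithm starts any phase, it thus runs at most $2+\log(b_1/f_{\min})$ of them.
\end{proof}

\begin{lemma}\label{lem:final}
The returned state $s$ is a $2p$-approximate pure Nash equilibrium.
\end{lemma}

\begin{proof}
Players who are still free at the end pay nothing. Let $u$ be frozen after phase $i$, in the state $t$, and let $Q$ be any strategy of $u$. Put $q=c_u(Q,t_{-u})$. Player $u$ has no $p$-move in $t$, so $b_i<c_u(t)\le pq$.

By Lemmas~\ref{lem:step} and~\ref{lem:key}, all later moves together change the cost of any strategy of $u$ by at most
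\[3pn^2m\sum_{j>i}b_j\le6pn^2m\,b_{i+1}=\frac{b_i}{4p}\le\frac q4.\]
Hence $c_u(s)\le(p+\frac14)q$ and $c_u(Q,s_{-u})\ge\frac34q$. The ratio is at most $2p$.
\end{proof}

Finally, the potential never increases, so Lemma~\ref{lem:harmonic} gives
\[c(s)\le\phi(s)\le\phi(s^0)\le H_W\,c(s^0).\]
This completes the proof of Theorem~\ref{thm:reduction}.

\subsection{Testing Strong Smoothness}\label{sec:test}

Let $L=\lceil2\log n\rceil+10$. Together with Theorem~\ref{thm:reduction}, the following result proves Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:test}
In undirected networks there is a deterministic polynomial-time $\lambda$-test with $\lambda=7000L^2$.
\end{theorem}

We show that cheap routings correspond to cheap solutions of a covering problem, and then search for the group with a linear program. Several ingredients are known. Distances under an inflated demand are used in~\cite{CK}. Ball packings are combined with girth bounds in~\cite{AAB}. We select centers as in~\cite{Pl} and use the greedy spanner of~\cite{ADDJS}. Our rounding of a density program by thresholds follows~\cite{CHKS}.

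\subsubsection*{Routings and covers}

In this part, the $g_e$ are arbitrary non-decreasing subadditive functions on $\mathbb R_{\ge0}$ with $g_e(0)=0$, and $g(P)=\sum_eg_e(y_e(P))$. For all $x\ge0$ and $k>0$,
\begin{equation}\label{eq:sub}
g_e(x)\le\lceil x/k\rceil\, g_e(k)\le(1+x/k)\,g_e(k).
\end{equation}

Fix a scale $\sigma_0>0$, and put $\sigma_i=2^i\sigma_0$ for the \emph{levels} $i=0,\dots,L-1$. Give every player $u$ a \emph{budget} $h_u>0$, which stands for a cost per unit of weight. Let $d_{u,i}$ be the shortest path distance for the edge lengths $g_e(\sigma_i/h_u)$, and let
\[B_{u,i}(a,r)=\{v\in V:d_{u,i}(a,v)\le r\}.\]
A larger budget gives smaller distances: if $h_{u'}\le h_u$, then $d_{u,i}\le d_{u',i}$.

The \emph{rank} $\rho_u$ is the least level $i$ with $d_{u,i}(a_u,\bar a_u)\le\sigma_i$, or $L$ if there is no such level. Player $u$ is \emph{admissible} if $\rho_u<L$. Her two terminals are \emph{open} at the levels $i<\rho_u$. A vertex that is a terminal of several players is treated separately for each of them.

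A \emph{cover} of a set $C$ of players is a vector $z=(z_{i,v})\ge0$ such that
\[\sum_{v\in B_{u,i}(a,2\sigma_i)}z_{i,v}\ge1\qquad\text{for all }u\in C,\ a\in\{a_u,\bar a_u\},\ i<\rho_u.\]
Its \emph{price} is $\|z\|=\sum_{i,v}\sigma_iz_{i,v}$.

\begin{claim}\label{cl:net}
Fix a set $C$, a level $i$ and a radius $r$. Among the terminals of $C$ that are open at level $i$, one can select in polynomial time a subset with two properties. The balls of radius $r$ around the selected terminals, each in the distance of its own player, are pairwise disjoint. Every open terminal of every $u\in C$ is within $d_{u,i}$-distance $2r$ of a selected terminal.
\end{claim}

\begin{proof}
Scan the open terminals in order of non-decreasing budget. Select a terminal if its ball is disjoint from the balls of all terminals selected before. If a terminal $a$ of $u$ is not selected, then its ball meets that of a selected terminal $a'$ of a player $u'$ with $h_{u'}\le h_u$. Since $d_{u,i}\le d_{u',i}$, we get $d_{u,i}(a,a')\le2r$.
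\end{proof}

For a routing $P$ of $F$ with loads $y_e=y_e(P)$, define the \emph{unit share} of $u\in F$ as $\theta_u=\sum_{e\in P_u}g_e(y_e)/y_e$. Then
\begin{equation}\label{eq:shares}
\sum_{u\in F}w_u\theta_u=g(P).
\end{equation}

\begin{lemma}\label{lem:cover}
Let $P$ be a routing of $F$, and let $C\subseteq F$ consist of players with $\theta_u\le h_u/2$. Then $C$ has a cover of price at most $4L\,g(P)$. If $\sigma_{L-1}\ge2g(P)$, then all players of $C$ are admissible.
\end{lemma}

\begin{proof}
Let $a$ be a terminal of $u\in C$ that is open at level $i$, and put $k=\sigma_i/h_u$. Under the edge lengths $g_e(k)$, the path $P_u$ is longer than $\sigma_i$. Follow $P_u$ from $a$, and let $Q_a$ be its first initial segment of length more than $\sigma_i$. Every edge of $Q_a$ has an endpoint in $B_{u,i}(a,\sigma_i)$. By~\eqref{eq:sub},
\[\sigma_i<\sum_{e\in Q_a}g_e(k)\le\sum_{e\in Q_a}g_e(y_e)+k\theta_u\le\sum_{e\in Q_a}g_e(y_e)+\frac{\sigma_i}2.\]
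Thus $\sum_{e\in Q_a}g_e(y_e)>\sigma_i/2$. In particular $g(P)>\sigma_i/2$, which for $i=L-1$ gives the second statement.

Apply Claim~\ref{cl:net} with $r=\sigma_i$, and let $I_i$ be the selected set. The balls of its members are disjoint, so each edge lies in at most two of the segments $Q_a$ with $a\in I_i$. Hence $\sigma_i|I_i|\le4g(P)$. Set $z_{i,v}=1$ for $v\in I_i$ and $z_{i,v}=0$ otherwise. By the claim, $z$ is a cover. Its price is at most $4L\,g(P)$.
\end{proof}

\begin{lemma}\label{lem:route}
Given a set $C$ of admissible players and a cover $z$ of $C$, one can compute in polynomial time a routing $P$ of $C$ with
\[g(P)\le36\|z\|+24\sigma_0|C|+18L^2\sum_{u\in C}w_uh_u.\]
\end{lemma}

\begin{proof}
\emph{Centers.} Apply Claim~\ref{cl:net} at every level $i$ with $r=2\sigma_i$, and let $N_i$ be the selected set. Its balls are disjoint, and each has $z$-mass at least one at level $i$. Therefore $\sum_{i\ge0}\sigma_i|N_i|\le\|z\|$. Each terminal $a$ of $u$ that is open at level $i$ has a center $\nu_i(a)\in N_i$ with $d_{u,i}(a,\nu_i(a))\le4\sigma_i$. Let $N_{-1}$ be the set of all terminals of $C$, and put $\nu_{-1}(a)=a$.

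\emph{Requests.} A player $u$ of rank $\rho$ will travel along the sequence
\[\nu_{-1}(a_u),\ \nu_0(a_u),\dots,\nu_{\rho-1}(a_u),\ \nu_{\rho-1}(\bar a_u),\dots,\nu_0(\bar a_u),\ \nu_{-1}(\bar a_u).\]
We call its consecutive pairs her \emph{requests}. There are $2\rho+1\le2L$ of them. The pair $\{\nu_{i-1}(a),\nu_i(a)\}$ has level $i$, and the middle pair has level $\rho$. A request of level $i$ has both ends in $N_{i-1}\cup N_i$.

If $d_{u,i}(v,v')\le\kappa\sigma_i$, then by~\eqref{eq:sub} a shortest path $Q$ between $v$ and $v'$ satisfies $\sum_{e\in Q}g_e(x)\le\kappa(\sigma_i+h_ux)$ for all $x\ge0$. Join $\nu_{i-1}(a)$ to $\nu_i(a)$ by two such paths through $a$. The resulting bound is
\[4(\sigma_i/2+h_ux)+4(\sigma_i+h_ux).\]
Join the middle pair by three such paths through $a_u$ and $\bar a_u$. The resulting bound is
\[8(\sigma_\rho/2+h_ux)+(\sigma_\rho+h_ux).\]
The path from $a$ to $\nu_{-1}(a)$ is empty, so these bounds also hold at level $0$. Thus every request of $u$ of level $i$ comes with a walk $Q$ such that
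\begin{equation}\label{eq:link}
\sum_{e\in Q}g_e(x)\le6\sigma_i+9h_ux\qquad\text{for all }x\ge0,
\end{equation}
where edges are counted with multiplicity.

\emph{Links.} For each level separately, scan its requests in order of non-decreasing budget. Accept a request as a \emph{link}, unless its ends coincide or are already joined by a path of at most $L$ links of that level. Every request of $u$ is then served by at most $L$ links, and each of them was accepted for a player with budget at most $h_u$.

The links of level $i$ form a simple graph on $N_{i-1}\cup N_i$ with no cycle of length at most $L+1$. This graph has at most $2n$ vertices, since all centers are terminals. Let $k=\lceil\log(2n)\rceil$, so that $2k\le L$. In a subgraph of minimum degree at least three, the non-backtracking walks of length $k$ from one vertex would reach more than $2^k\ge2n$ distinct vertices. Hence every nonempty subgraph has a vertex of degree at most two. It follows that there are at most $2(|N_{i-1}|+|N_i|)$ links of level $i$.

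\emph{Routing.} Send each player along the walks of the links that serve her requests, and delete cycles to obtain a path $P_u$. Let $x_\ell$ be the weight sent over link $\ell$, counted with multiplicity. Let $i(\ell)$ be the level of $\ell$, and $h(\ell)$ the budget of the player for whom it was accepted. Monotonicity, subadditivity and~\eqref{eq:link} give
\begin{align*}
g(P)&\le\sum_\ell\big(6\sigma_{i(\ell)}+9h(\ell)x_\ell\big)\\
&\le12\sum_{i=0}^{L-1}\sigma_i\big(|N_{i-1}|+|N_i|\big)+9\cdot2L\cdot L\sum_{u\in C}w_uh_u.
\end{align*}
Since $\sigma_i=2\sigma_{i-1}$ and $|N_{-1}|\le2|C|$, the first term is at most $36\|z\|+24\sigma_0|C|$.
\end{proof}

\subsubsection*{Finding the group}

\begin{proof}[Proof of Theorem~\ref{thm:test}]
Let $g_e=g^s_e$, and write $\pi_u=c_u(s)$ and $\pi(F)=c_F(s)$. The test tries every value $\pi^*\in\{\pi_u:u\in A\}$. It sets
\[\sigma_0=\frac{\pi^*}{512n}\qquad\text{and}\qquad h_u=\frac{\pi_u}{216L^2w_u},\]
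so that $\sigma_{L-1}\ge n\pi^*$. Let $A^*$ be the set of admissible players $u\in A$ with $\pi^*/n\le\pi_u\le\pi^*$. If $A^*$ is nonempty, the test solves the linear program
\begin{align*}
\min\ \|z\|&\\
\sum_{u\in A^*}\pi_u\xi_u&=1\\
\sum_{v\in B_{u,i}(a,2\sigma_i)}z_{i,v}&\ge\xi_u&&\text{for all }u\in A^*,\ a\in\{a_u,\bar a_u\},\ i<\rho_u\\
\xi,z&\ge0.
\end{align*}
For each positive value $\tau$ among the $\xi_u$, the vector $z/\tau$ is a cover of $C_\tau=\{u:\xi_u\ge\tau\}$. The test routes $C_\tau$ by Lemma~\ref{lem:route}, and it returns the routing if it is a group move. If no trial gives a group move, it reports strong smoothness. All of this takes polynomial time.

Suppose that $s$ is not strongly $\lambda$-smooth on $A$. Then some $F\subseteq A$ has a routing $P$ with $\pi(F)>\lambda g(P)$. We show that the trial with $\pi^*=\max_{u\in F}\pi_u$ succeeds.

The players of $F$ with $\pi_u<\pi^*/n$ pay at most $\pi^*$ in total, and the others pay at least $\pi^*$. So the former account for at most half of $\pi(F)$. The players of $F$ with $\theta_u>h_u/2$ have $\pi_u<432L^2w_u\theta_u$. By~\eqref{eq:shares}, they pay at most $432L^2g(P)\le\pi(F)/4$ in total. The remaining players form a set $C$ with $\pi(C)\ge\pi(F)/4$.

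We have $2g(P)\le\pi(F)\le n\pi^*\le\sigma_{L-1}$. By Lemma~\ref{lem:cover}, the set $C$ lies in $A^*$ and has a cover of price at most $4L\,g(P)$. Divide this cover and the indicator vector of $C$ by $\pi(C)$. The result is feasible for the program, so the optimal solution $(\xi,z)$ has
\[\|z\|\le\frac{4L\,g(P)}{\pi(C)}\le\frac{16L}{\lambda}.\]

Choose $\tau$ to maximize $\tau\,\pi(C_\tau)$, and call the maximum $Z$. Number the players of $A^*$ by non-increasing $\xi_u$, and put $\Pi_j=\pi_1+\dots+\pi_j$. Then $\xi_j\Pi_j\le Z$ for all $j$. All $\Pi_j$ lie between $\pi^*/n$ and $n\pi^*$, and $\pi_j/\Pi_j\le\ln(\Pi_j/\Pi_{j-1})$ for $j\ge2$. Therefore
\[1=\sum_j\pi_j\xi_j\le Z\sum_j\frac{\pi_j}{\Pi_j}\le Z(1+2\ln n)\le ZL.\]
It follows that $\|z/\tau\|\le16L^2\pi(C_\tau)/\lambda$. Moreover, $\sigma_0|C_\tau|\le\pi(C_\tau)/512$. By Lemma~\ref{lem:route}, the routing computed for $C_\tau$ has modified cost at most
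\[\Big(\frac{576}{7000}+\frac{24}{512}+\frac{18}{216}\Big)\pi(C_\tau)\le\frac{\pi(C_\tau)}4.\]
It is therefore a group move.
\end{proof}

In a Shapley game, minimizing the social cost is the Steiner forest problem, which has a polynomial-time $2$-approximation~\cite{AKR}. We use such a solution as $s^0$ in Theorem~\ref{thm:main}.

\begin{corollary}
In every undirected Shapley game with $n\ge2$ unweighted players, an $O(\log^3n)$-approximate pure Nash equilibrium of social cost at most $2H_n\cdot\opt$ can be computed in polynomial time. With weights, the two factors are $O(\log^2n\log W\log(2w_{\max}))$ and $2H_W$.
\end{corollary}

\section{Buy-at-Bulk Network Design}

In the buy-at-bulk problem we are given non-decreasing subadditive functions $g_e$ with $g_e(0)=0$, and we seek a routing $P$ of all players that minimizes $g(P)$. Lemmas~\ref{lem:cover} and~\ref{lem:route} apply to this setting. There are no current costs from which to derive the budgets, so we let the linear program choose them.

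\begin{proof}[Proof of Theorem~\ref{thm:bab}]
Let $U$ be the sum, over all players, of the cheapest cost of routing that player alone. Subadditivity and monotonicity give $\opt\le U\le n\cdot\opt$. We may assume that $U>0$. Put $\sigma_0=U/n^2$. Then $n\sigma_0\le\opt$ and $\sigma_{L-1}\ge2\,\opt$.

The candidate budgets of player $u$ are $\sigma_j/w_u$ for $0\le j<L$. Write $\rho^j_u$ and $B^j_{u,i}$ for her rank and her balls under candidate $j$. As $j$ grows, the rank does not increase and the balls do not shrink. We solve
\begin{align*}
\min\ \|z\|+L^2\sum_{u,j}\sigma_j\xi_{u,j}&\\
\sum_j\xi_{u,j}&=1&&\text{for all }u\\
\xi_{u,j}&=0&&\text{whenever }\rho^j_u=L\\
\sum_{v\in B^j_{u,i}(a,2\sigma_i)}z_{i,v}&\ge\sum_{j'\le j}\xi_{u,j'}&&\text{for all }u,\ j,\ a\in\{a_u,\bar a_u\},\ i<\rho^j_u\\
\xi,z&\ge0.
\end{align*}

To bound the optimum, take an optimal routing with unit shares $\theta_u$. For each $u$, choose the least $j$ with $\sigma_j\ge2w_u\theta_u$. It exists because $w_u\theta_u\le\opt$, and it satisfies $\sigma_j\le4w_u\theta_u+\sigma_0$. Under these budgets, Lemma~\ref{lem:cover} shows that all players are admissible and gives a cover of price at most $4L\cdot\opt$. Set $\xi_{u,j}=1$ for the chosen candidates and $\xi_{u,j}=0$ otherwise. The constraints for larger $j$ hold by the monotonicity of ranks and balls. By~\eqref{eq:shares}, the value of the program is at most $4L\cdot\opt+5L^2\opt\le9L^2\opt$.

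Now let $(\xi,z)$ be an optimal solution. Let $j(u)$ be the least $j$ with $\sum_{j'\le j}\xi_{u,j'}\ge1/2$, and set $h_u=\sigma_{j(u)}/w_u$. Then $\xi_{u,j(u)}>0$, so $u$ is admissible. The vector $2z$ is a cover of all players. The candidates $j\ge j(u)$ carry at least half of the mass of $u$, so $w_uh_u\le2\sum_j\sigma_j\xi_{u,j}$. Lemma~\ref{lem:route} gives a routing of cost at most
\[72\|z\|+24n\sigma_0+36L^2\sum_{u,j}\sigma_j\xi_{u,j}\le(648L^2+24)\,\opt.\qedhere\]
\end{proof}

In a game with economies of scale, the function $g_e(x)=\lceil x\rceil f_e(\lceil x\rceil)$, with $g_e(0)=0$, is non-decreasing and subadditive. Theorem~\ref{thm:bab} therefore supplies a starting state for Theorem~\ref{thm:main}.

\begin{corollary}
In every undirected game with economies of scale and $n\ge2$ players, the equilibrium of Theorem~\ref{thm:main} can be chosen to have social cost $O(\log^2n\log W)\cdot\opt$.
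\end{corollary}

\section{Conclusion and Open Problems}

Modified costs and smoothness for subsets were introduced in~\cite{SV} to improve constant factors for increasing cost functions. Applied to group moves, they reduce the factor for undirected network design from polynomial to polylogarithmic.

The main remaining question is whether a constant factor can be achieved in polynomial time. We prove no lower bound. In the unweighted case, two of our three logarithms come from the test. The third comes from comparing the potential of a group with the sum of its costs.

Undirected edges are used only in the test. Theorem~\ref{thm:reduction} and its proof hold for arbitrary strategy sets, provided that best responses can be computed. It would be interesting to find good tests for directed networks, and better tests for planar ones.

\appendix
\section{Appendix}\label{app}
\subsection*{Proofs omitted from Section~\ref{sec:prelim}}

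\begin{proof}[Proof of Lemma~\ref{lem:harmonic}]
We have $\phi_e(x)-\phi_e(x-r)=\sum_{j=1}^rf_e(x-r+j)$. By~\eqref{eq:scale},
\[f_e(x)\le f_e(x-r+j)\le\frac{x}{x-r+j}\,f_e(x)\le\frac rj\,f_e(x),\]
where the last step follows from $(r-j)(x-r)\ge0$. Summing over $j$ proves the first statement. For the second, take $r=x=x_e(s)$ and sum over the used edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:move}]
Fix an edge $e$. Let $x=x_e(s)$ and $y=y_e(P)$, and let $r$ be the weight of the players of $F$ who use $e$ in $s$. The new load is $x'=x-r+y$. We read $rf_e(x)$ as zero when $r=0$. These terms sum to $c_F(s)$ over all edges.

(a) It suffices to show that
\[\phi_e(x')-\phi_e(x)+rf_e(x)\le2g^s_e(y).\]
For $r=0$ this follows from $f_e\le f'_e$. Let $r\ge1$, so that $x\ge1$. Then
\[\phi_e(x')-\phi_e(x)+rf_e(x)\le\sum_{i=1}^yf_e(\max\{x,\,x-r+i\}).\]
For $y\ge r$ the two sides are equal. For $y<r$ the left side is at most $yf_e(x)$ by Lemma~\ref{lem:harmonic}, and this is the right side. Since $r\le x$, the argument $\max\{x,x-r+i\}$ lies between $(x+i)/2$ and $x+i$. By~\eqref{eq:scale}, the $i$-th term is at most $2f_e(x+i)\le2f'_e(x+i)$.

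(b) Let $e\in Q$ with $x'\ne x$. In the states $(Q,s_{-v})$ and $(Q,s'_{-v})$, the loads of $e$ are $x+\omega$ and $x'+\omega$, for the same $\omega\in\{0,w_v\}$. Let $k<k'$ be these two numbers in increasing order. We have $w_v\le k$ and $kf_e(k)\le k'f_e(k')$. Hence
\[0\le w_v\big(f_e(k)-f_e(k')\big)\le(k'-k)f_e(k')\le|x'-x|\,f_e(\max\{x,x'\}).\]
If $x'<x$, the right side is at most $rf_e(x)$. If $x'>x$, it is at most $\phi_e(x')-\phi_e(x)\le g^s_e(y)$. Summing over $e\in Q$ proves the statement.

(c) Let $e\in P_u$. Then $y=w_u$ and $x'\le x+w_u$. By $f'_e\le2f_e$ and Lemma~\ref{lem:harmonic},
\[g^s_e(w_u)\le2\big(\phi_e(x+w_u)-\phi_e(x)\big)\le2H_{w_u}w_uf_e(x+w_u)\le2H_{w_u}w_uf_e(x').\]
Summing over $e\in P_u$ proves the statement.
\end{proof}

\end{document}
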